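\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{exam}[prop]{Example}

\newcommand{\bA}{\mathbb A}
\newcommand{\bE}{\mathbb E}
\newcommand{\bG}{\mathbb G}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\sB}{\mathsf B}
\newcommand{\sH}{\mathsf H}
\newcommand{\sL}{\mathsf L}
\newcommand{\sN}{\mathsf N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fX}{\mathfrak X}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Res}{\operatorname{Res}}
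\newcommand{\Hom}{\operatorname{Hom}}

\title[The Batyrev--Manin conjecture for solvable groups]
{The Batyrev--Manin conjecture for equivariant compactifications of
homogeneous spaces of solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Batyrev--Manin conjecture for every big line bundle on every smooth projective
equivariant compactification of $G/H$, where $G$ is a connected solvable linear group over a
number field and $H$ is connected. Neither the group nor the boundary is assumed to be split.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Fix a number field $F$, a smooth projective variety $X$ over $F$, and a big line bundle $L$ on $X$.
An adelic metric on $L$ determines a height $\sH$ on $X(F)$. For an open subset $U\subset X$ put
$$
\sN(U,\sB):=\#\{x\in U(F)\mid \sH(x)\le \sB\}.
$$
Let $a$ be the least real number such that $aL+K_X$ lies in the pseudo-effective cone
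$\Lambda_{\rm eff}(X)\subset \Pic(X)_\bR$, and let $b$ be the codimension of the smallest face
containing this class. The conjecture of Batyrev and Manin \cite{BM} is the formula
\begin{equation}
\label{eqn:BM}
\sN(U,\sB)\sim \mathsf c\,\sB^{a}\log(\sB)^{b-1},\qquad \sB\to\infty,
\end{equation}
for a suitable $U$ and some $\mathsf c>0$. The case $L=-K_X$ is Manin's conjecture \cite{FMT}.
The constant was interpreted in \cite{Peyre} and \cite{BT-pol}. In general one has to remove a
thin set rather than a closed one, see \cite{LST}.

Among varieties with a dense orbit of a linear group, \eqref{eqn:BM} has been studied for:
\begin{itemize}
\item flag varieties \cite{FMT} and wonderful compactifications \cite{STT}, \cite{GMO};
\item toric varieties \cite{BT-toric}, \cite{BT-general} and compactifications of vector groups
\cite{CT-vec};
\item bi-equivariant compactifications of unipotent groups \cite{ST};
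\item one-sided compactifications of the $ax+b$ group over $\bQ$ \cite{TT}, \cite{Wang}.
\end{itemize}

The problem for general solvable groups was taken up by Tanimoto and Tschinkel \cite{TT}, who
showed that the one-dimensional automorphic representations produce the expected main term.
Takloo-Bighash, Tanimoto and Tschinkel \cite{TTT} have now proved Manin's conjecture for
compactifications of a connected solvable group $G$ itself. There $L=-K_X$, and the boundary has
strict normal crossings unless $G$ is a torus or unipotent. The same paper treats other
polarizations in the unipotent setting, as well as semisimple groups and a class of spherical
varieties. Here we treat all polarizations and all connected stabilizers.

\begin{main}
Let $G$ be a connected solvable linear algebraic group over $F$, let $H\subsetneq G$ be a connected
closed subgroup, and let $X$ be a smooth projective equivariant compactification of $U=G/H$.
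Then \eqref{eqn:BM} holds, with $\mathsf c>0$, for every big line bundle $L$ and every adelic metric
on it. If $L=-K_X$, then $\mathsf c$ is Peyre's constant and the rational points are equidistributed
with respect to the Tamagawa measure.
\end{main}

By equivariant resolution the theorem applies to singular compactifications, such as log terminal
Fano varieties. It gives an asymptotic formula for the usual height on any orbit of $G$ in a
projective space which has a rational point with connected stabilizer. It also covers every
polarization of a spherical variety of a quasi-split group, provided that the open Borel orbit has
such a point. Connectedness cannot be dropped. The Hilbert scheme of two points on
$\bP^1\times\bP^1$ has a dense solvable orbit with stabilizer $\bZ/2$, and \eqref{eqn:BM} fails for
$-K_X$ on all of its open subsets \cite{LR}. We do not obtain an error term, nor the meromorphic
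continuation of the height zeta function asked for in \cite{TT}.

In \cite{TTT}, cancellation comes from averaging over the $v$-adic points which meet a well-chosen
boundary component. For general $L$ only some components contribute to the main term, and these may
give no local cancellation at all (Example~\ref{exam:motions}). We therefore argue globally.
The normalized counting measures have limits which are invariant under $G(F)$, and the average of
any limit over the unipotent radical is known (Section~\ref{sect:heights}). We show that a measure
with these two properties is unique (Sections~\ref{sect:vector} and \ref{sect:general}). The
arithmetic input is an inverse theorem for multilinear sums of Kloosterman fractions with arbitrary
numerators (Section~\ref{sect:sums}). It does not need a variable in which the phase is polynomial,
and so it applies to anisotropic tori.

Several ingredients are borrowed. The reduction to fibres follows \cite{BT-pol}, \cite{CT-vec}.
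The computation of the average adapts the main terms of \cite{BT-toric}, \cite{TT}, \cite{TTT}.
Measures of Patterson--Sullivan type were applied to rational points in \cite{MS}. Our uniqueness
statement is analogous to the uniqueness of the critical KMS state in \cite{BC}, and
Lemma~\ref{lemm:torus} is a variant of the ergodicity theorem of \cite{LN}. We insert primes through
the Tur\'an--Kubilius inequality, as in \cite{Katai}. The pigeonhole argument in
Section~\ref{sect:sums} was suggested by the larger sieve \cite{Gallagher} and the entropy
decrement method \cite{Tao}.

\section{Geometry}
\label{sect:geom}

This section reduces the problem to polarizations which behave like $-K_X$. A bar denotes base
change to an algebraic closure of $F$, and $\fX^*,\fX_*$ are the geometric character and
cocharacter lattices.

Let $G$ act on the left, and let $o\in U(F)$ be the base point. Write $G=N\rtimes T$ and
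$H=H_u\rtimes T_0$, with $N,H_u$ unipotent and $T_0\subset T$ tori. The fibres of
$$
\rho\colon U\to T_U:=T/T_0
$$
are the $N$-orbits, and $\bar U$ is the product of $\bar T_U$ and an affine space. Hence $U$ is affine,
$\Pic(\bar U)=0$, and the units on $\bar U$ are the constant multiples of characters of $T_U$.
The boundary $D=X\setminus U$ is a divisor. We index its components $D_\iota$ by $\cI$ over $F$ and
by $\bar\cI$ over $\bar F$. Each $\iota\in\bar\cI$ defines $\lambda_\iota\in\fX_*(T_U)$ by
$\langle\chi,\lambda_\iota\rangle=\operatorname{ord}_{D_\iota}(\chi)$.

By Borel's fixed point theorem, every nonempty complete linear system on $\bar X$ has a member
supported on the boundary. Thus $\Lambda_{\rm eff}(X)$ is spanned by the $D_\iota$. In particular,
$a$ is rational, and it is positive since $\bar X$ is rational. Choose an effective $\bQ$-divisor
$$
\Delta\sim_\bQ aL+K_X,
$$
supported on $D$, with the largest possible support. Put $X^\circ:=X\setminus\operatorname{Supp}\Delta$.
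The boundary components meeting $X^\circ$ are called \emph{active}, and they are indexed by
$\cI^\circ$ and $\bar\cI^\circ$. The components of $\Delta$ span the smallest face containing
$aL+K_X$, so
\begin{equation}
\label{eqn:pic}
b=\operatorname{rk}\Pic(X^\circ),\qquad
\Pic(\bar X^\circ)=\operatorname{coker}\bigl(\fX^*(T_U)\to\bZ^{\bar\cI^\circ}\bigr).
\end{equation}

An equivariant birational morphism $f\colon X'\to X$, with $X'$ smooth and projective, replaces
$\Delta$ by $f^*\Delta+K_{X'/X}$. This removes from $X^\circ$ a subset of codimension at least two, and
does not change $a$ or $b$. We may thus assume, whenever convenient, that $\bar D$ has strict normal
crossings.

We call $(X,L)$ \emph{strongly primitive} if $\mathcal O(X^\circ)=F$ and $\Pic(\bar X^\circ)$ is
torsion-free. The first condition says that every nonconstant regular function on $\bar U$ has a
pole along an active component.

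\begin{exam}
\label{exam:anti}
A wedge product of $\dim X$ vector fields induced by $G$ vanishes along $D$. Hence $-K_X-D$ is
effective and $-K_X$ is big. For $L=-K_X$ we have $a=1$ and $X^\circ=X$, so the pair is strongly primitive.
\end{exam}

\begin{exam}
\label{exam:motions}
Let $G=\bG_a^2\rtimes{\rm SO}_2$, let $T_1,T_2$ be the groups of rotations about two different points,
and let $C_i\supset T_i$ be their smooth completions. Choose $X\supset G$ on which the boundary divisors
of both varieties $G\times^{T_i}C_i$ appear. Let $\Delta$ be the sum of the other boundary components,
and put $L=-K_X+\Delta$. This pair is strongly primitive. For almost all $v$, the $v$-adic points
meeting a given active component transversally, and no other component, form a single
$G(\fo_v)$-orbit.
\end{exam}

\begin{lemm}
\label{lemm:span}
If $(X,L)$ is strongly primitive, the $\lambda_\iota$, $\iota\in\bar\cI^\circ$, generate $\fX_*(T_U)$
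and satisfy a relation in which all coefficients are positive integers.
\end{lemm}

\begin{proof}
The map in \eqref{eqn:pic} is injective with torsion-free cokernel, so its dual is onto.
No nonzero character is nonnegative on all these $\lambda_\iota$, so the cone they span is the whole space.
\end{proof}

Let $\sH_\Delta$ be a height attached to $\Delta$.

\begin{prop}
\label{prop:reduction}
There is a countable partition $U(F)=\bigsqcup_k\mathcal U_k$ with the following properties.
\begin{enumerate}
\item For each $k$ there are $X_k\supset U_k=G_k/H_k$ as in the Main Theorem and a morphism
$f_k\colon X_k\to X$ such that $(X_k,f_k^*L)$ is strongly primitive with invariants $a,b$. Moreover,
$f_k$ maps $U_k(F)$ onto $\mathcal U_k$, with all fibres of the same finite size.
\item For each $C$, only finitely many $\mathcal U_k$ contain a point with $\sH_\Delta\le C$.
\end{enumerate}
\end{prop}

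\begin{proof}
\emph{Step 1.} We first reduce to the case $\mathcal O(X^\circ)=F$. Each finite-dimensional
$G$-submodule $W\subset\mathcal O(X^\circ)$ gives a map $\phi\colon X^\circ\to W^*$. Choose $W$ so that
the stabilizer of $\phi(o)$ is minimal. Then every function on $X^\circ$ comes from the orbit
$Y=\phi(U)$, which is affine.

We claim that $\phi(X^\circ)=Y$. Otherwise, by the Lie--Kolchin theorem, the ideal of the boundary of
$Y$ in its closure contains a nonzero eigenfunction over $\bar F$. Its norm is a unit on $U$ which is
regular on $X^\circ$ and has a zero there. Adding a small multiple of its divisor would enlarge the
support of $\Delta$. This proves the claim, and hence $\mathcal O(X^\circ)=\mathcal O(Y)$.

Let $x\in U(F)$ and $y=\phi(x)$. Flat base change along the orbit map $G\to Y$ turns $X^\circ$ into
$G\times X^\circ_y$. Thus the fibre $X_y^\circ$ is smooth and $\mathcal O(X^\circ_y)=F$, so it is
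geometrically irreducible. It contains $G_y/G_x$ as an open subset, so $G_y$ is connected.
Consequently, the geometric boundary components of $X^\circ$ and $X_y^\circ$ correspond bijectively.
Every geometric character of $G_y$ extends to $G$, so restriction gives
$\Pic(\bar X^\circ)\simeq\Pic(\bar X_y^\circ)$. In particular, $\dim X_y^\circ>0$.

After blowing up outside $X^\circ$, the map $\phi$ extends to a morphism from $X$ to a projective space.
The fibre $X_y$ is a smooth $G_y$-equivariant compactification of $G_y/G_x$ with trivial normal
bundle. The restriction of $L$ is big, since $L$ is the sum of an ample class and an effective
boundary divisor. Its adjoint class is represented by $\Delta|_{X_y}$, which has support
$X_y\setminus X^\circ_y$ and therefore Iitaka dimension zero. So $X_y$ has invariants $a,b$.
The functions in $W$ have poles only along $\Delta$, so $\phi$ has bounded height where
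$\sH_\Delta\le C$.

\emph{Step 2.} Assume now that $\mathcal O(X^\circ)=F$. The active $\lambda_\iota$ span a
Galois-stable sublattice of finite index in $\fX_*(T_U)$. It corresponds to an isogeny $T'\to T_U$, with
kernel $\mu$. The pullback of this isogeny to $U$ is unramified along the active components, so it
extends to a $\mu$-torsor over $X^\circ$. Partition $U(F)$ by the class of the fibre in
${\rm H}^1(F,\mu)$. Points with $\sH_\Delta\le C$ are integral on $X^\circ$ outside a finite set of
places depending on $C$, so they lie in finitely many classes.

A nonempty class is the image of $U'(F)$, where $V\to X^\circ$ is the corresponding twist and $U'$ is its
restriction to $U$. The connected solvable group $G'=G\times_{T_U}T'$ acts on $V$. It is transitive on
$U'$, with connected stabilizers. Let $f\colon X'\to X$ be an equivariant resolution of the
normalization of $X$ in $U'$, with $V\subset X'$. By the ramification formula, $af^*L+K_{X'}$ is
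represented by an effective divisor with support $X'\setminus V$. The ring $\mathcal O(V)$ is integral
over $F$, hence equal to $F$. Thus $a$ is unchanged and $X'^\circ=V$. Since $\mu\subset G'$ preserves each
geometric boundary component, exactly one component lies over each active $D_\iota$, and it has the same
cocharacter. By \eqref{eqn:pic}, $\Pic(\bar V)$ is the quotient of $\Pic(\bar X^\circ)$ by its torsion.
\end{proof}

\section{Heights and their averages}
\label{sect:heights}

Here we prove an upper bound for all $L$, and compute the average of the counting function over the
unipotent radical. We assume that $\bar D$ has strict normal crossings. Write $\bA$ for the adeles of $F$,
with $\bA/F$ of volume $1$, and $[Q]=Q(\bA)/Q(F)$ for an algebraic group $Q$. The space $[N]$ is compact
of Tamagawa volume $1$.

An adelic metric is a family of continuous $v$-adic metrics, almost all of which come from one model.
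For a suitable $e\ge1$, choose sections $s$ of $L^{\otimes e}$ and $\omega$ of $K_X^{\otimes e}$, regular
and invertible on $U$, with $a\operatorname{div}(s)+\operatorname{div}(\omega)=e\Delta$. Put
$$
\operatorname{div}(s)=e\sum_\iota d_\iota D_\iota,\qquad \sH_v=\|s\|_v^{-1/e},\qquad
\omega_v=|\omega|_v^{1/e},\qquad \tau_v=\sH_v^{-a}\omega_v.
$$
Then $\sH=\prod_v\sH_v$ is defined on $U(\bA)$. The measures $\tau_v$ are finite because $\Delta\ge0$.
The group $G$ acts on $\omega$ through an $F$-character.

Let $S$ be a finite set of places, containing the archimedean ones, outside which all our data have good
reduction. For $v\notin S$, the function $\sH_v$ is $G(\fo_v)$-invariant and equals $1$ on $U(\fo_v)$.
If a geometric component $D_\iota$ is defined over $F_v$, its \emph{tube} $Y_{\iota,v}\subset U(F_v)$ is
the set of points which meet $D_\iota$ with multiplicity one and meet no other component. The tube is
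$G(\fo_v)$-invariant, $\rho$ maps it onto $\lambda_\iota(\varpi_v)T_U(\fo_v)$, and on it
$\sH_v=q_v^{d_\iota}$. Denef's formula \cite[Section 4.1]{CT-vol} and the Lang--Weil estimate give
\begin{equation}
\label{eqn:local}
\tau_v(U(\fo_v))=\sL_v(1,\fX^*(T_U))^{-1},\qquad
\tau_v(Y_{\iota,v})=q_v^{-1}+O(q_v^{-3/2})\quad(\iota\text{ active}).
\end{equation}
For some $\delta>0$, the rest of $U(F_v)$ has measure $O(q_v^{-1-\delta})$, even when weighted by the
$(-\delta)$-th power of the distance to $D$.

Since $\operatorname{div}(s)$ is invariant, $\sH_v(gx)/\sH_v(x)$ extends continuously to all
$x\in X(F_v)$. Thus $G(\bA)$ acts continuously on $X(\bA)\times\bR$, and on $X^\circ(\bA)\times\bR$, by
\begin{equation}
\label{eqn:action}
g(x,h)=\Bigl(gx,\ h+\sum_v\log\frac{\sH_v(g_vx_v)}{\sH_v(x_v)}\Bigr).
\end{equation}
The counting measure
$$
\sigma_\sB:=\frac{1}{\sB^a(1+|\log\sB|)^{b-1}}\sum_{x\in U(F)}\delta_{(x,\ \log(\sH(x)/\sB))}
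$$
is $G(F)$-invariant. Let $\sigma^N_\sB:=\int_{[N]}n\sigma_\sB\dd n$ be its average.

Let $\mathrm dx$ be the measure on $U(\bA)$ built from the $\omega_v$ with the normalizing factors
of the Tamagawa measure of $T_U$. A fibre of $\rho$ over a rational point contains exactly one
$N(F)$-orbit, and unipotent groups have Tamagawa number $1$. Since $T_0$ is connected, the map
$T(\bA)\to T_U(\bA)$ is open. Unfolding therefore gives, for $f\in C_c(T(\bA))$,
\begin{equation}
\label{eqn:unfold}
\int_{T(\bA)}f(t)\int_{[N]}\sum_{x\in U(F)}\varphi(tnx)\dd n\dd t=
\int_{U(\bA)}f^\flat(\rho(x))\,\varphi(x)\dd x.
\end{equation}
Here $f^\flat\in C_c([T_U])$ is the density of the image of $f(t)\,\mathrm dt$, divided by the modulus of
$t$ on $U(\bA)$. We always take $f\ge0$ of integral $1$, and enlarge $S$ so that $f$ is
$T(\fo_v)$-invariant for $v\notin S$.

To evaluate the right side, let $F_\iota$ be the field of constants of $D_\iota$, and put
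$$
R^\circ=\prod_{\iota\in\cI^\circ}\Res_{F_\iota/F}\bG_m,\qquad
\mathcal A=\Bigl([T_U]\Big/\prod_{v\notin S}T_U(\fo_v)\Bigr)\times\bR.
$$
The $\lambda_\iota$ define $\lambda\colon R^\circ\to T_U$. Let $\Lambda\colon[R^\circ]\to\mathcal A$ send $r$ to
$(\lambda(r),-\sum_\iota d_\iota\log|r_\iota|)$. Consider two measures on $\mathcal A$:
\begin{itemize}
\item $\mathfrak m$, the image of $\prod_{v\notin S}\tau_v/\tau_v(U(\fo_v))$ under $(\rho,\log\sH)$;
\item $\mathfrak z$, the image under $\Lambda$ of the measure which gives mass
$\prod_\iota{\rm N}\mathfrak a_\iota^{-1}$ to each tuple of integral ideals of the $F_\iota$ prime to $S$.
\end{itemize}
Both are convolutions of local factors. By \eqref{eqn:local} and the sentence following it, these factors
agree up to $O(q_v^{-1-\delta})$. Hence
\begin{equation}
\label{eqn:conv}
\mathfrak m=\varepsilon*\mathfrak z,
\end{equation}
where $\varepsilon$ is a finite signed measure with moments of all orders. Moments refer to the norm $|y|$ of
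the image of $y$ under the proper map $\mathcal A\to\Hom(\fX^*(T_U)^{\rm Gal},\bR)\times\bR$.

\begin{prop}
\label{prop:upper}
The measures $\sigma_\sB$ are uniformly bounded on $X(\bA)\times[-C,C]$ for each $C$, and
$\sN(U,\sB)\ll\sB^a\log(\sB)^{b-1}$. Moreover,
\begin{equation}
\label{eqn:tail}
\lim_{C\to\infty}\limsup_{\sB\to\infty}
\frac{\#\{x\in U(F)\mid\sH(x)\le\sB,\ \sH_\Delta(x)>C\}}{\sB^a\log(\sB)^{b-1}}=0.
\end{equation}
\end{prop}

\begin{proof}
On the vectors $(\log{\rm N}\mathfrak a_\iota)$, the map $\Lambda$ induces a linear map
$$
\Lambda_\bR\colon\bR^{\cI^\circ}\to\Hom(\fX^*(T_U)^{\rm Gal},\bR)\times\bR.
$$
The kernel of its first component is the dual of $\Pic(X^\circ)_\bR$. On this kernel the second component
is the pairing with $L$. As $L$ is big, the pairing is positive on the nonzero vectors of the kernel
which lie in the positive orthant. So $\Lambda_\bR$ is proper on the orthant and has kernel of dimension
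$b-1$. The ideals in a unit cube have bounded total mass. Hence
\begin{equation}
\label{eqn:growth}
\mathfrak z(y+\mathcal C)\ll_{\mathcal C}(1+|y|)^{b-1}
\end{equation}
for compact $\mathcal C\subset\mathcal A$. The image of $\prod_{v\in S}\tau_v$ in $\mathcal A$ also has all
moments. By \eqref{eqn:unfold} and \eqref{eqn:conv}, the measures $f*\sigma_\sB^N$ are uniformly bounded on
each $X(\bA)\times[-C,C]$. Compact subsets of $G(\bA)$ change $h$ by a bounded amount, so the same holds for
$\sigma_\sB$. Summing over dyadic ranges bounds $\sN(U,\sB)$.

For small rational $\eta>0$, the class $L-\eta\Delta$ is big and has the same invariants $a,b$. The points
counted in \eqref{eqn:tail} satisfy $\sH\,\sH_\Delta^{-\eta}\le \sB C^{-\eta}$, and we apply the upper bound
to this height.
\end{proof}

Assume now that $(X,L)$ is strongly primitive, and put $\mathsf P=\Pic(\bar X^\circ)$. Following \cite{Peyre},
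\cite{BT-pol}, define a measure on $X^\circ(\bA)$ by
$$
\tau=\lim_{z\to1}(z-1)^b\sL(z,\mathsf P)\cdot\prod_v\sL_v(1,\mathsf P)^{-1}\tau_v,
$$
with $\sL_v=1$ at archimedean places. It is finite. Put $\beta=\#{\rm H}^1(F,\mathsf P)$. Let $\alpha$ be the volume
of the set of $y\in\Hom(\Pic(X^\circ),\bR)$ with $y(L)=1$ and $y(D_\iota)\ge0$ for $\iota\in\cI^\circ$. The volume is
taken for $\mathrm dy/\mathrm d\,y(L)$, where $\mathrm dy$ gives the dual lattice covolume $1$.

By Lemma~\ref{lemm:span}, $\lambda$ is surjective and its kernel is a torus. So
$\cT:=\lambda([R^\circ])$ is an open subgroup of finite index in $[T_U]$. Zariski locally on $X^\circ$,
the map $\rho$ is the product of a morphism to $T_U$ and the image under $\lambda$ of local equations of the
boundary. Hence $U(\bA)\to[T_U]/\cT$ extends continuously to $X^\circ(\bA)$. Its fibre $X^\circ(\bA)^\bullet$
over $1$ is open and closed, and contains $X^\circ(F)$.

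\begin{prop}
\label{prop:average}
If $(X,L)$ is strongly primitive, then $\sigma_\sB^N$ converges vaguely on $X^\circ(\bA)\times\bR$ to
$$
\sigma_\infty:=\alpha\beta\cdot\tau|_{X^\circ(\bA)^\bullet}\otimes e^{ah}\,\mathrm dh.
$$
\end{prop}

\begin{proof}
By Hecke's theorem, the integral ideals of $F_\iota$ are equidistributed in the idele class group modulo
the units outside $S$. With our weights, a unit interval of $\log{\rm N}\mathfrak a_\iota$ has limiting mass
$\operatorname{res}_{z=1}\zeta^S_{F_\iota}(z)$. Let $\varrho$ be the product of these residues. By
Lemma~\ref{lemm:span}, the fibre $\Lambda_\bR^{-1}(0,1)$ meets the interior of the orthant. So near
$\Lambda_\bR^{-1}(0,\log\sB)$ we may assume that all norms tend to infinity. It follows that the translate
of $\mathfrak z/\log(\sB)^{b-1}$ by $-\log\sB$ converges to a Haar measure on $\Lambda([R^\circ])=\cT\times\bR$.

We determine its normalization from $0\to\fX^*(T_U)\to\fX^*(R^\circ)\to\mathsf P\to0$. Put
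$i=\#{\rm H}^1(F,\fX^*(T_U))$, and let $i'$ be the order of the Tate--Shafarevich group of $T_U$. The active
components span a sublattice of index $i$ in $\Pic(X^\circ)$. So the limit projects to $i\alpha\varrho$ times
Lebesgue measure on the target of $\Lambda_\bR$. The kernel of
${\rm H}^2(F,\fX^*(T_U))\to{\rm H}^2(F,\fX^*(R^\circ))$ is ${\rm H}^1(F,\mathsf P)$. By Poitou--Tate duality, its
quotient by the $i'$ locally trivial classes is dual to $[T_U]/\cT$. Thus $\cT$ has index $\beta/i'$. The
Tamagawa number of $T_U$ is $i/i'$ by \cite{Ono}. The limit is therefore
$\alpha\beta\varrho\,\mathrm dt|_{\cT}\,\mathrm dh$, with $\mathrm dt$ the Tamagawa measure.

It suffices to test against $\varphi(x_S,h)\prod_{v\notin S}\mathbf 1_{X^\circ(\fo_v)}$, for large $S$.
Restricting $\tau_v$ to $X^\circ(\fo_v)$ preserves \eqref{eqn:conv}. The measure $\varepsilon$ is then supported
on $\cT\times\bR$ and has total mass $\prod_{v\notin S}\sL_v(1,\mathsf P)^{-1}\tau_v(X^\circ(\fo_v))$. By
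\eqref{eqn:growth}, dominated convergence applies in \eqref{eqn:unfold}. When $f^\flat$ is supported in $\cT$,
it gives $f*\sigma^N_\sB\to(\int f^\flat\dd t)\,\sigma_\infty$. The $\sigma_\sB^N$ are locally bounded, so we
conclude by shrinking the support of $f$ to the identity.
\end{proof}

\section{Exponential sums}
\label{sect:sums}

This section is independent of the previous ones. We show that a certain multilinear sum attached to a
point of $\bA_K/K$ can be large only if the point has a distinguished lift to $\bA_K$.

Let $E$ be a Galois extension of $\bQ$ of finite degree, and put
$$
R=(\Res_{E/\bQ}\bG_m)^J,\qquad \mathcal R=R(\bR)\times R(\widehat\bZ).
$$
Let $K$ be a finite product of number fields, $\fo_p$ the maximal order of $K\otimes\bQ_p$, and $\psi$ the
standard character of $\bA_K/K$. Let $\chi\colon R\to\Res_{K/\bQ}\bG_m$ be a homomorphism. Its weights are
monomials in the conjugates of the $J$ coordinates. We assume that
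\begin{equation}
\label{eqn:weights}
\text{the weights are distinct, and each has a positive and a negative exponent.}
\end{equation}
Fix a small compact neighborhood $\cV=(\cV_\infty\times\cV_f)^J$ of $1$ in $\mathcal R$. Here $\cV_\infty$ is a
product of intervals and annular sectors, and $\cV_f$ is the principal congruence subgroup of some level $q_0$.

\begin{lemm}
\label{lemm:complete}
Let $\phi$ be a morphism from $R^n$ to the affine space $K$ whose image lies in no affine hyperplane over
$\bar\bQ$.
\begin{enumerate}
\item For $y\in(K\otimes\bQ_p)\setminus\fo_p$, the mean of $\psi_p(y\phi)$ on $R(\bZ_p)^n$ is $O(p^{-1/2})$.
\item The mean of $\psi(y\phi)$ on $\cV^n$ tends to $0$ as $y\to\infty$ in $\bA_K$.
\end{enumerate}
\end{lemm}

\begin{proof}
For large $p$, the phase in (1) is $p^{-k}g$, with $k\ge1$ and $g$ of bounded degree and nonconstant modulo $p$.
If $k=1$ we use Weil's bound. If $k>1$, a residue disc on which $\mathrm dg\not\equiv0$ contributes zero, and
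the other discs have total measure $O(1/p)$.

The mean in (2) is a product of local means. By (1), it suffices to let $y\to\infty$ at one place. The sum of
sufficiently many independent copies of $\phi$ is a dominant map. So a convolution power of the image measure
is absolutely continuous, and the Riemann--Lebesgue lemma applies.
\end{proof}

A \emph{prime element} is an integer $\pi$ of $E$ whose absolute norm is a prime $p$ unramified in $E$. For real
$u>0$, let $\Pi(u)$ be the set of prime elements in $u\cV_\infty$ which are $\equiv1\bmod q_0$. We use two
classical facts about their distribution in boxes and in invertible residue classes.
\begin{itemize}
\item Boxes of size comparable to $u$ and classes to moduli $\log(u)^{O(1)}$ contain asymptotically the expected
number of prime elements \cite{Mitsui}. In particular, $\#\Pi(u)\asymp u^{[E:\bQ]}/\log u$.
\item Boxes with sides $u^{1-o(1)}$ and classes to moduli $u^{o(1)}$ contain at most a constant times the expected
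number. This is the Brun--Titchmarsh inequality, a consequence of the sieve in $\fo_E$ \cite{Huxley}.
\end{itemize}

Fix $M\ge2$ and let $P\to\infty$. Implied constants may depend on all the fixed data, including $\cV$ and $M$. Put
$$
\ell_0=\log P,\qquad \ell_i=P^{i/10}\quad(1\le i\le4).
$$
A \emph{block} is a set $\cB=\cB_0\times\dots\times\cB_4$, where
$$
\cB_i=\prod_{j=1}^J\Pi(u_{ij})\subset R(\bQ),\qquad M^{2j}\ell_i\le\log u_{ij}\le M^{2j+1}\ell_i.
$$
Each factor of $\cB_i$ has at least $e^{\ell_i}$ elements. The \emph{primes of} a tuple $\pi$ are the norms of its
entries; they are distinct. By \eqref{eqn:weights}, for $\pi\in\cB_i$ each component of $\chi(\pi)\in K^\times$ has
a zero and a pole above the primes of $\pi$, and is a unit elsewhere.

Fix $k$ larger than the orders of these zeros and poles. Suppose that to each prime element in the block, of
norm $p$, we have attached an arbitrary element of $p^{-k}\fo_p\subset\bA_K$. For $\pi$ in a product of some of
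the $\cB_i$, let $\eta_\pi$ be the sum of the elements attached to its entries, let $\chi(\pi)$ be the product of
the corresponding values of $\chi$, and put
$$
A_\pi z:=\chi(\pi)(z+\eta_\pi).
$$
This map acts on $\bA_K$ and on $\bA_K/K$. An adele $z$ is \emph{adapted} to $\pi$ if $A_\pi z$ is integral at the
primes of $\pi$. It is adapted to $(\pi,\pi')$ if and only if it is adapted to both $\pi$ and $\pi'$.

Let $\|z\|$ be the product of $1+|z_\infty|$ and the least positive integer clearing the denominators of $z$. We
call $z$ \emph{moderate} if $\log\|z\|\le P^{1/2}$. Below, $\vartheta_i$ denotes a function on $\cB_i$ with
$|\vartheta_i|\le1$, and $\bE$ denotes the uniform average.

\begin{lemm}
\label{lemm:disjoint}
Two distinct moderate lifts of a point of $\bA_K/K$ are both adapted to at most a proportion $O(P^{-1/2})$ of
$\cB_i$.
\end{lemm}

\begin{proof}
Let $\kappa\in K$ be their difference. If both are adapted to $\pi$, then $\chi(\pi)\kappa$ is integral at the
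primes of $\pi$. So a fixed nonzero component of $\kappa$ vanishes above one of these primes. It vanishes above
only $O(P^{1/2})$ primes.
\end{proof}

\begin{lemm}
\label{lemm:three}
Fix $\epsilon>0$. Let $P$ be large, and suppose that $z\in\bA_K/K$ satisfies
$$
\bigl|\bE_{\pi\in\cB_0\times\cB_1\times\cB_2}\ \vartheta_0\vartheta_1\vartheta_2\,\psi(A_\pi z)\bigr|\ge\epsilon.
$$
Then $z$ has a lift $\tilde z$, with $\log\|\tilde z\|\ll\ell_2$, which is adapted to a proportion at least
$\epsilon^2/5$ of $\cB_0$.
\end{lemm}

\begin{proof}
Write $\pi=(\pi_0,\pi_1,\pi_2)$. We first replace $\cB_1$ by a short sample. Let $y$ be a nonintegral adele supported
at the primes of some $\pi_0$, with components in $p^{-2k}\fo_p$. Modulo integral adeles there are $P^{O(1)}$ such $y$.
Their denominators are $\ell_1^{O(1)}$, so Mitsui's theorem and Lemma~\ref{lemm:complete}(1) give
\begin{equation}
\label{eqn:sample}
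\bE_{\pi_1}\psi(\chi(\pi_1)y)=o(1)
\end{equation}
uniformly in $y$. Draw $\lceil\ell_0^2\rceil$ elements of $\cB_1$ independently. By Hoeffding's inequality, there is
a sample $\mathcal S$ on which \eqref{eqn:sample} still holds for all $y$, and on which the hypothesis holds with
$\epsilon/2$. From now on $\pi_1\in\mathcal S$.

Represent $z$ in a fixed bounded fundamental domain whose finite components are integral. For each $\pi_2$, choose
$\kappa(\pi_2)\in K$ so that $A_{\pi_2}z-\kappa(\pi_2)$ lies in this domain. Then $\log\|\kappa(\pi_2)\|\ll\ell_2$, and
$$
\psi(A_\pi z)=\psi\bigl(\chi(\pi_0)\chi(\pi_1)w\bigr),\qquad w=\chi(\pi_2)(z+\eta_\pi)-\kappa(\pi_2).
$$
Only the infinite place and the primes of $\pi_0$ and $\pi_1$ contribute to this character.

Partition $\cB_2$ into classes by recording two kinds of data. The first is $w_\infty$, to precision $e^{-C\ell_1}$ with
$C$ large. The second is $w_p$ modulo $p^k$, for every $\pi_1\in\mathcal S$ and every prime $p$ of $\pi_1$. These data
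do not involve $\pi_0$. The number of classes is $\exp(O(\ell_0^2\ell_1))=\exp(o(\ell_2))$.

Let $\pi_2,\pi_2'$ lie in the same class, and put $d=\chi(\pi_2)-\chi(\pi_2')$. The quotient of the two corresponding
values of $\psi(A_\pi z)$ is $\psi(\chi(\pi_1)y)+o(1)$, where $y$ is the part of
$$
\chi(\pi_0)\bigl(d(z+\eta_{\pi_0})-\kappa(\pi_2)+\kappa(\pi_2')\bigr)
$$
at the primes of $\pi_0$. Note that $y$ does not depend on $\pi_1$. Choose $\pi_2$ uniformly, and then $\pi_2'$ uniformly
in its class. Apply the Cauchy--Schwarz inequality to the averages over classes, and then average over $\pi_1$ using
\eqref{eqn:sample}. We find that $y$ is integral with probability at least $\epsilon^2/4-o(1)$.

A given $\pi_2$ shares a prime with a proportion $O(e^{-\ell_2})$ of $\cB_2$. Multiplying by the number of classes, we
see that $\pi_2$ and $\pi_2'$ share a prime with probability $o(1)$. Fix a pair without common primes for which $y$ is
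integral for a proportion $\epsilon^2/4-o(1)$ of the $\pi_0$. Each component of $d$ has a pole, so $d\in K^\times$. Put
$$
\tilde z=z-(\kappa(\pi_2)-\kappa(\pi_2'))/d.
$$
Then $\log\|\tilde z\|\ll\ell_2$, and $y$ is the part of $dA_{\pi_0}\tilde z$ at the primes of $\pi_0$. Since $d$ is a unit
outside $O(\ell_2)=o(P)$ primes, the lemma follows.
\end{proof}

The last two factors of the block make the size of the lift bounded.

\begin{prop}
\label{prop:inverse}
For each $\epsilon>0$ there are $\delta>0$ and a compact set $\mathcal C\subset\bA_K$ such that the following holds for
all large $P$. If $z\in\bA_K/K$ satisfies
$$
\bigl|\bE_{\pi\in\cB}\ \vartheta_0\cdots\vartheta_4\,\psi(A_\pi z)\bigr|\ge\epsilon,
$$
then $z$ has a moderate lift $\tilde z$ with $A_\pi\tilde z\in\mathcal C$ for a proportion at least $\delta$ of the
$\pi\in\cB$.
\end{prop}

\begin{proof}
Write $\pi=(\pi',\pi'')$, with $\pi''=(\pi_3,\pi_4)$. Call $\pi''$ heavy if the average over $\pi'$ has modulus at least
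$\epsilon/2$. Let $\mathcal Z$ be the set of moderate lifts of $z$ adapted to a proportion at least $\epsilon^2/20$ of
$\cB_0$. By Lemma~\ref{lemm:disjoint}, $\#\mathcal Z\le40/\epsilon^2$.

For heavy $\pi''$, apply Lemma~\ref{lemm:three} to $A_{\pi''}z$, with $\eta_{\pi'}$ replaced by $\chi(\pi'')\eta_{\pi'}$.
Since $\ell_4=o(P^{1/2})$, we obtain $\tilde z\in\mathcal Z$ with
\begin{equation}
\label{eqn:small}
\log\|A_{\pi''}\tilde z\|\ll\ell_2.
\end{equation}
The primes occurring in $\cB_3\times\cB_4$ exceed $e^{\ell_3}$, so $A_{\pi''}\tilde z$ is integral at all of them. In
particular, $\pi''$ lies in the product set $\mathcal G(\tilde z)\subset\cB_3\times\cB_4$ of pairs to which $\tilde z$ is
adapted. If $\tilde z$ is not integral at one of these primes, then \eqref{eqn:small} can hold only for pairs containing
that prime, and these form a proportion $o(1)$. We discard such $\tilde z$, and also those which never satisfy
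\eqref{eqn:small}.

The remaining sets $\mathcal G(\tilde z)$ cover the heavy pairs and are disjoint, up to sets of density $o(1)$, by
Lemma~\ref{lemm:disjoint}. For one of them,
$$
\bigl|\bE_{\pi\in\cB}\ \mathbf 1_{\mathcal G(\tilde z)}(\pi'')\,\vartheta_0\cdots\vartheta_4\,\psi(A_\pi\tilde z)\bigr|
\ge2\epsilon_1,\qquad\epsilon_1:=\epsilon^3/200.
$$
Hence $\mathcal G(\tilde z)$ has density at least $\epsilon_1$. Also, for a proportion at least $\epsilon_1$ of the $\pi'$,
the average over $\pi''$ has modulus at least $\epsilon_1$. Fix such a $\pi'$.

Put $u_i=(u_{ij})_j\in R(\bR)$ and $y=\chi(u_3u_4)A_{\pi'}\tilde z$. By \eqref{eqn:small}, $\log\|y\|\ll\ell_2$. For
$i=3,4$, let $r_i\in\cV$ be $\pi_i/u_i$, with its components at the primes of $\pi_i$ replaced by $1$. For
$\pi''\in\mathcal G(\tilde z)$ we have
\begin{equation}
\label{eqn:cong}
A_\pi\tilde z\equiv\chi(r_3r_4)\,y\pmod{\textstyle\prod_p\fo_p}.
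\end{equation}
Cut $\cV$ into cells, defined by boxes of size $\exp(-O(\ell_2))$ and by congruences to a modulus $\exp(O(\ell_2))$, so
that $\psi(\chi(rr')y)$ is constant up to $o(1)$ on products of cells. By Brun--Titchmarsh, the probability that $r_i$
lies in a cell is at most a constant times the measure of the cell. Therefore
$$
\Bigl|\int_{\cV^2}g(r)g'(r')\,\psi(\chi(rr')y)\dd r\dd r'\Bigr|\gg\epsilon_1
$$
for some functions with $|g|,|g'|\le1$. Two applications of Cauchy--Schwarz show that the mean of $\psi(y\phi)$ on $\cV^4$
is $\gg\epsilon_1^4$, where
$$
\phi=(\chi(r)-\chi(\tilde r))(\chi(r')-\chi(\tilde r')).
$$
By \eqref{eqn:weights} and the independence of characters, Lemma~\ref{lemm:complete}(2) applies to $\phi$. So $y$ lies in
a fixed compact set. By \eqref{eqn:cong}, the proposition holds with $\delta=\epsilon_1^2$.
\end{proof}

\section{Vector groups}
\label{sect:vector}

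We now prove the uniqueness statement for commutative quotients of $N$. Throughout this section $F=\bQ$, the pair
$(X,L)$ is strongly primitive, and $\bar D$ has strict normal crossings. Put
$$
\Omega=G(\bR)\times\prod_pU(\bQ_p)\times\bR,\qquad\Gamma=N(\bA)\,T(\bQ),
$$
where the product is unrestricted. The group $G(\bA)$ acts on points $x=(x_\infty,(x_p),h)$ of $\Omega$ as in
\eqref{eqn:action}, with the sum taken over the finite places. Let $\mu_p$ be the probability measure proportional to
$\tau_p$. Let $\mu_\infty$ be a measure on $G(\bR)$ which transforms like $\omega_\infty$ under left translations. By the
product formula,
$$
m=\mu_\infty\otimes\prod_p\mu_p\otimes e^{ah}\,\mathrm dh
$$
is $\Gamma$-invariant. A \emph{test function} is a continuous, compactly supported function of $x_\infty$, $h$ and finitely
many $x_p$.

A \emph{family} on a $\Gamma$-space is a measurable $\Gamma$-equivariant map $x\mapsto\nu_x$ from $\Omega$ to measures of
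mass at most $1$ on that space. We ignore null sets. By \cite[Appendix B]{Zimmer}, a map which is equivariant almost
everywhere for each group element may be taken strictly equivariant on an invariant conull set.

We use the Tur\'an--Kubilius inequality in the following form. Let $Y_i$ be active tubes at primes $p_i$, with boundedly
many at each prime, and let $w_i\ge0$ have sum $1$. By independence and \eqref{eqn:local},
\begin{equation}
\label{eqn:TK}
\sum_i\frac{w_i\mathbf 1_{Y_i}}{\mu_{p_i}(Y_i)}\quad\text{has mean $1$ and variance }\ O\Bigl(\sum_iw_i^2p_i\Bigr).
\end{equation}

Let $E$ be a Galois number field splitting $T$ and all boundary components. Let $\cP$ be the set of norms $p\notin S$ of
prime elements. Then $\sum_{p\in\cP}1/p=\infty$, and $G(\bQ_p)$ is transitive on $U(\bQ_p)$ for $p\in\cP$. By
Lemma~\ref{lemm:span}, we can choose $\lambda_1,\dots,\lambda_J$ generating $\fX_*(T)$ as a semigroup, with $\lambda_j$
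lifting the cocharacter of an active component $D_j$; repetitions are allowed. Let $d_j$ be the corresponding coefficient
$d_\iota$. Define
$$
\gamma\colon R\to T,\qquad\gamma(r)=\prod_j\gamma_j(r_j),\qquad\gamma_j={\rm N}_{E/\bQ}\circ\lambda_j.
$$

A prime element $\pi$ of norm $p\in\cP$ gives an embedding $E\to\bQ_p$, and hence a tube $Y_{j,\pi}$ around $D_j$. The sets
$U(\bZ_p)$ and $\gamma_j(\pi)^{-1}Y_{j,\pi}$ are $T(\bZ_p)$-invariant and project onto $T_U(\bZ_p)$. The group $N(\bQ_p)$ is
transitive on the fibres of $\rho$. So to $x_p\in U(\bZ_p)$ we can attach a random element $n_\pi\in N(\bQ_p)$ such that
$\gamma_j(\pi)n_\pi x_p$ is uniform in $Y_{j,\pi}$ when $x_p$ is uniform in $U(\bZ_p)$. Here uniform means with respect to
$\mu_p$. We call
$$
x\mapsto\gamma_j(\pi)n_\pi x
$$
the \emph{insertion} of $\pi$, and the reverse operation its \emph{removal}. Insertion is carried out by an element of
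$\Gamma$. It preserves $\mu_q$, the set $U(\bZ_q)$ and the tubes at every other prime $q\notin S$. The place $p$ adds
$d_j\log p$ to $h$.

\begin{lemm}
\label{lemm:torus}
Let $\mathcal M$ be a separable metric space on which $G(\bA)$ acts continuously through finitely many places. Let
$f\colon\Omega\to\mathcal M$ be measurable and $\Gamma$-equivariant. Then $f$ is independent of $h$, and it is
$G(\bQ_p)$-equivariant for every $p\in\cP$.
\end{lemm}

\begin{proof}
Let $\bR$ act by translating $h$, and trivially on $\mathcal M$. Let $\Gamma'\subset G(\bA)\times\bR$ be the group of
elements under which $f$ is equivariant. We claim that $\Gamma'$ contains
$$
g_u=\bigl(\gamma_j(u),\ d_j\log|{\rm N}u_\infty|\bigr),\qquad u\in(E\otimes\bR)^\times\times\widehat\fo_E^\times.
$$
Choose $\pi\in\bigcup_{n\le i\le n^2}\Pi(2^i)$ with probability proportional to $1/p$. Then choose a prime element $\pi'$,
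of norm $p'\neq p$, uniformly subject to $\pi'/\pi$ lying within $\epsilon_n$ of $u$ at infinity and at the primes below
$1/\epsilon_n$. Let $\epsilon_n\to0$ slowly. By Mitsui's theorem, a given prime element of norm $q$ is chosen as $\pi$ or
as $\pi'$ with probability $O(1/(q\log n))$.

Let $m_0$ be the normalized restriction of $m$ to a compact set of $(x_\infty,h)$. Let $x$ have law $m_0$ conditioned on
$x_p\in Y_{j,\pi}$ and $x_{p'}\in U(\bZ_{p'})$. Let $x'$ be obtained by removing $\pi$ and inserting $\pi'$. By
\eqref{eqn:TK}, as $n\to\infty$ the law of $x$ tends to $m_0$ in total variation. Likewise, the law of $x'$ is within
$o(1)$ of a measure of bounded density with respect to $m$, supported over a fixed compact set of $(x_\infty,h)$.

In the product topology, the distance between $x'$ and $g_ux$ tends to $0$ in probability. By Lusin's theorem, so does
the distance between $f(x')$ and $f(g_ux)$. But $f(x')=\gamma_j(\pi'/\pi)f(x)$ for large $n$, and this approaches
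$\gamma_j(u)f(x)$. The claim follows.

There is a nontrivial relation $\sum n_j\lambda_j=0$ with $n_j\ge0$. Since $L$ is $\bQ$-equivalent to a boundary divisor
with positive coefficients, we have $\sum n_jd_j>0$. Taking $u=t^{n_j}$ with $t\in\bR_{>0}$ and multiplying over $j$, we
see that $\Gamma'\supset\bR$. Hence $\Gamma'\supset\gamma(\mathcal R)$. For $p\in\cP$ the primes above $p$ are principal, so
$R(\bQ_p)\subset R(\bQ)\mathcal R$. Finally, $\gamma(R(\bQ_p))=T(\bQ_p)$.
\end{proof}

Let $Z$ be a representation of $T$ over $\bQ$, and let $c\colon N\to Z$ be a $T$-equivariant homomorphism. We let $nt\in G$
act on $Z$ by $z\mapsto tz+c(n)$. Then $\Gamma$ acts on $Z(\bA)$ and on $[Z]$. The characters of $[Z]$ are $\psi\circ\xi$,
for $\xi\in Z^*(\bQ)$. For a family $\nu$ on $[Z]$, put
$$
\Phi_\xi(x)=\int\psi(\xi(z))\dd\nu_x(z).
$$

Suppose that $\xi\ne0$ and $\Phi_\xi\neq0$. Replace $Z$ by the quotient dual to the $T$-span of $\xi$. The measure $\nu_x$
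is invariant under the stabilizer of $x_p$ in $N(\bQ_p)$. So $\xi$ vanishes on $t\,c(H_u)$ for a set of $t\in T(\bQ_p)$ of
positive measure, where $p\in\cP$, and hence for all $t$. Thus $c(H_u)=0$, and we have an equivariant morphism
$$
\zeta\colon U\to Z,\qquad go\mapsto g\cdot0.
$$
The module $Z^*$ is now cyclic over the \'etale algebra generated by $T(\bQ)$. We may therefore identify $Z$ with this
algebra and $\xi$ with the trace. If $T$ does not fix $\xi$, then $Z=K$ or $Z=K\times\bQ$, where $K\ne0$ has distinct
nontrivial weights and $T$ acts trivially on $\bQ$. By the choice of the $\lambda_j$, the composition $\chi$ of $\gamma$
with the action on $K$ satisfies \eqref{eqn:weights}.

\begin{prop}
\label{prop:lift}
In this situation, assume that $T$ does not fix $\xi$. Then there is a nonzero family $\tilde\nu$ on $\bA_K$ whose image in
$\bA_K/K$ is at most the image of $\nu$.
\end{prop}

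\begin{proof}
\emph{Step 1.} Choose a test function $\varphi$ with $|\varphi|\le1$ and $|\int\Phi_\xi\varphi\dd m|=3\epsilon>0$. Let
$\Omega_0$ be defined by a compact neighborhood of its support in the same coordinates, which we take to include the places
in $S$. We first choose $\cV$ small in terms of $\varphi$, then $M$ large, and finally let $P\to\infty$.

Consider all blocks in which the $u_{ij}$ are powers of $2$. For $\pi=(\pi_{ij})$ in one of them, let $Y_\pi\subset\Omega$ be
the set of points lying in all the tubes $Y_{j,\pi_{ij}}$. Put
$$
\mathcal D=\mathcal N^{-1}\sum_\pi\mathbf 1_{Y_\pi},
$$
with $\mathcal N$ chosen so that $\mathcal D$ has mean $1$. This is a product of $5J$ independent variables, each of variance
$O_\cV(1/\log M)$ by \eqref{eqn:TK}. For large $M$ we thus have $|\int\Phi_\xi\varphi\mathcal D\dd m|\ge2\epsilon$.

\emph{Step 2.} Let $\Omega_\cB$ be the set of $x$ with $x_p\in U(\bZ_p)$ for all primes $p$ occurring in the block $\cB$.
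The sum of $1/p$ over these primes is $o(1)$. For $x\in\Omega_\cB$, choose the random elements of $N(\bQ_p)$ for all prime
elements in the block. For $\pi\in\cB$, let $n_\pi$ be the product of those attached to its entries, and put
$x^\pi=\gamma(\pi)n_\pi x$. The element $\gamma(\pi)n_\pi$ acts on $\bA_K$ as $A_\pi$, with $\eta_\pi=c(n_\pi)$. We also write
$A_\pi$ for its action on $[Z]$. The components $\zeta(n_\pi x_p)-\zeta(x_p)$ of $\eta_\pi$ lie in $p^{-k}\fo_p$ for a fixed
$k$.

The image of $m|_{\Omega_\cB}$ under $x\mapsto x^\pi$ is a constant multiple of $m$ on a subset of $Y_\pi$ of relative measure
$1-o(1)$. The reciprocal of the constant is
$$
\prod_{i,j}\omega_p\bigl(\gamma_j(\pi_{ij})^{-1}Y_{j,\pi_{ij}}\bigr)\big/\omega_p(U(\bZ_p)),\qquad p=|{\rm N}\pi_{ij}|.
$$
By \eqref{eqn:local}, each factor is asymptotic to a fixed power of $p$. Dividing each factor by its maximum on the block, we
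get a weight $\vartheta=\vartheta_0\cdots\vartheta_4$ on $\cB$. For small $\cV$ we have $1/2\le\vartheta\le1$.

Now use the equivariance of $\nu$. We obtain a measure $\Xi$ on quadruples consisting of a block $\cB$, a point
$x\in\Omega_\cB$, a point $z\in[Z]$ and a choice of the random elements, such that
\begin{equation}
\label{eqn:insert}
\frac1{\mathcal N}\sum_\pi\int_{Y_\pi}\int\Psi_\pi(x,z)\dd\nu_x(z)\dd m(x)=
\int\bE_{\pi\in\cB}\,\vartheta(\pi)\Psi_\pi(x^\pi,A_\pi z)\dd\Xi+o(1).
\end{equation}
This holds for any uniformly bounded functions $\Psi_\pi$ which vanish for $x\notin\Omega_0$.

Let $\pi,\pi'\in\cB$. In the coordinates on which $\varphi$ depends, $x^\pi$ and $x^{\pi'}$ differ by a group element close to
$1$ and a small translation of $h$. Let $\Xi_0$ be the set of quadruples with $\varphi(x^\pi)\ne0$ for some $\pi$. For small
$\cV$, on $\Xi_0$ all the $x^\pi$ lie in $\Omega_0$, and $\varphi(x^\pi)$ varies by at most $\epsilon/(3m(\Omega_0))$. Taking
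$\Psi_\pi=\mathbf 1_{\Omega_0}$ gives $\Xi(\Xi_0)\le2m(\Omega_0)+o(1)$. Taking $\Psi_\pi=\varphi\cdot\psi\circ\xi$ then gives
$$
\int_{\Xi_0}\bigl|\bE_{\pi\in\cB}\,\vartheta(\pi)\,\psi(\xi(A_\pi z))\bigr|\dd\Xi\ge\epsilon.
$$
If $Z=K\times\bQ$, the last factor contributes a product of phases, one for each entry of $\pi$. These can be absorbed into the
$\vartheta_i$. From now on we project $z$, $\nu$ and $\zeta$ to $K$.

By Proposition~\ref{prop:inverse}, on a subset of $\Xi_0$ of measure $\gg1$ the point $z$ has a moderate lift $\tilde z$ with
$A_\pi\tilde z\in\mathcal C$ for a proportion $\gg1$ of the $\pi$. Being moderate, $\tilde z$ is integral at the primes of all
but a proportion $o(1)$ of the $\pi$.

\emph{Step 3.} For $(x,y)\in\Omega\times\bA_K$, put
$$
W_P(x,y)=\mathcal N^{-1}\#\bigl\{\pi\mid x\in Y_\pi,\ \chi(\pi)^{-1}(y-\zeta(x))\text{ is integral at the primes of }\pi\bigr\}.
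$$
Let $\nu_x^\sharp$ be the $K$-periodic measure on $\bA_K$ lifting $\nu_x$. We have
$\chi(\pi)^{-1}(A_\pi\tilde z-\zeta(x^\pi))=\tilde z-\zeta(x)$ at every finite place. So Step 2 and \eqref{eqn:insert} show that
$$
\int_{\Omega_0}\int_{\mathcal C}W_P(x,y)\dd\nu_x^\sharp(y)\dd m(x)\gg1.
$$
Since $W_P\le\mathcal D$, the $W_P$ are locally bounded in $\sL^2$. Hence they have a nonzero weak limit $W$ along a subsequence.

A fixed element of $\Gamma$ is integral at all large primes, so it preserves $W_P$ for large $P$. Thus $W$ is $\Gamma$-invariant.
Suppose that $y$ and $y+\kappa$, with $\kappa\in K$, both satisfy the condition defining $W_P$ for the same $\pi$. Then every
component of $\kappa$ vanishes above a prime of $\pi$. For $\kappa\neq 0$ in a given finite set and large $P$, this is impossible.
Hence, for any finite $\mathcal F\subset K$ and large $P$, we have $\sum_{\kappa\in\mathcal F}W_P(x,y+\kappa)\le\mathcal D(x)$.
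The function $\mathcal D$ depends only on large primes, so it tends weakly to $1$. Therefore $\sum_{\kappa\in K}W(x,y+\kappa)\le1$,
and $\tilde\nu_x=W(x,\cdot)\nu_x^\sharp$ is the required family.
\end{proof}

For any $Z$, let $\Sigma\subset Z(\bA)$ be the set of $z$ with
$$
\sum_{p\in\cP,\ z_p\notin pZ(\bZ_p)}1/p<\infty.
$$
This is a $T(\bQ)$-stable Borel $\bQ$-subspace of Haar measure zero. It contains $Z(\bR)$ and meets $Z(\bQ)$ only in $0$. We also
regard it as a subgroup of $[Z]$.

\begin{theo}
\label{theo:vector}
Let $\nu$ be a family on $[Z]$.
\begin{enumerate}
\item If $c$ is surjective, then $\nu_x$ is a multiple of Haar measure.
\item If $c=0$ and $Z$ is irreducible and nontrivial, then the restriction of $\nu_x$ to $[Z]\setminus\Sigma$ is a multiple of
Haar measure.
\end{enumerate}
\end{theo}

\begin{proof}
In (2), replace $\nu$ by its restriction to $[Z]\setminus\Sigma$. In both cases, suppose that $\Phi_\xi\ne0$ for some $\xi\ne0$,
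and make the reductions preceding Proposition~\ref{prop:lift}.

Assume first that $T$ fixes $\xi$. We are then in case (1), and $\zeta$ is a nonconstant $T$-invariant function on $U$. It has a
pole along an active component, of order $l$ say. For $p\in\cP$, let $Y_p$ be a tube around this component. On all but a
proportion $O(1/p)$ of the residue discs meeting $Y_p$, the function $\zeta$ is a unit constant times the $(-l)$-th power of a
local coordinate. So $\psi_p(\zeta)$ has mean $O(1/p)$ on $Y_p$. By $T(\bZ_p)$-invariance, it has the same mean on each fibre of
$\rho$ in $Y_p$. On $Y_p$ the function $\Phi_\xi(x)\overline{\psi_p}(\zeta(x_p))$ depends on $x_p$ only through $\rho(x_p)$.
Hence $\int\Phi_\xi\varphi\mathbf 1_{Y_p}\dd m=O(\mu_p(Y_p)/p)$ for each test function $\varphi$. Apply \eqref{eqn:TK}, with
weights proportional to $1/p$ on long ranges of large primes. This gives $\int\Phi_\xi\varphi\dd m=0$, a contradiction.

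Otherwise, Proposition~\ref{prop:lift} gives a family $\tilde\nu$ on $\bA_K$. Apply Lemma~\ref{lemm:torus} to its projections to
finitely many places. We find that $\tilde\nu_x$ is independent of $h$ and $G(\bQ_p)$-equivariant for $p\in\cP$. Let $(x,z)$ be a
random point for the normalization of $\mathrm d\tilde\nu_x(z)\dd m(x)$, restricted to a large compact set of $(x_\infty,h)$.

For $p\in\cP$ write $x_p=g_po$ and $w_p=g_p^{-1}z_p$. A finite measure on a vector space which is invariant under the split torus
$T_0(\bQ_p)$ is carried by its fixed points. So $w_p$ is fixed by $H$, and does not depend on the choice of $g_p$. By equivariance,
$w=(w_p)$ is independent of any finite number of the $x_p$, $p\in\cP$, and hence of all of them. These $x_p$ are independent, with
laws $\mu_p$. Fix an embedding $E\to\bQ_p$ for each $p$. The component of $z_p$ of weight $\chi_1\in\fX^*(T)$ is
\begin{equation}
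\label{eqn:component}
\zeta_1(x_p)+w_{p,1}\chi_1(x_p),
\end{equation}
where $\zeta_1$ and $w_{p,1}$ are the corresponding components of $\zeta$ and $w_p$. The second term is absent unless $\chi_1$ is a
character of $T_U$.

Call $p$ exceptional for $w$ if one of the functions \eqref{eqn:component} is nonintegral on half of some active tube. Since $z$ is
an adele, the second Borel--Cantelli lemma shows that almost surely $\sum1/p<\infty$ over the exceptional primes.

In case (2) we have $K=Z$ and $\zeta=0$. Every nontrivial character of $T_U$ has a pole along an active component. So
$w_p\in p\fo_p$ for all large nonexceptional $p$. Almost surely, $\sum1/p$ also converges over the primes with $x_p\notin U(\bZ_p)$.
Thus $z\in\Sigma$, which is impossible since $\nu_x(\Sigma)=0$.

In case (1) we reach a contradiction by showing that every large $p\in\cP$ is exceptional. The function $\zeta_1$ is not
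$N$-invariant, so it has a pole along an active $D_\iota$. This suffices if the second term of \eqref{eqn:component} is absent.
Otherwise, suppose that $p$ is not exceptional. Then $\zeta_1/\chi_1\in-w_{p,1}(1+p\bZ_p)$ on a proportion $1/2-O(1/p)$ of the tube.

A rational function of order $l$ along $D_\iota$ has leading $p$-adic digit $u^lg(\bar x)$ there, for a fixed nonzero function $g$
on $D_\iota$. Here $(u,\bar x)$ is uniform in $\mathbb F_p^\times\times D_\iota(\mathbb F_p)$, up to an error $O(1/p)$. This digit
takes each value with probability $O(1/p)$, unless $l=0$ and $g$ is constant. So $\zeta_1/\chi_1$ restricts to a constant
$-\kappa\in E^\times$ on $D_\iota$, and $w_{p,1}\equiv\kappa\bmod p$. The function $\zeta_1+\kappa\chi_1$ is not $N$-invariant either.
The same argument applied to it gives $w_{p,1}-\kappa\equiv\kappa'\bmod p$, with $\kappa'\in E^\times$ independent of $p$. This is
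absurd for large $p$.
\end{proof}

\section{The general case}
\label{sect:general}

We can now prove the precise form of our result.

\begin{theo}
\label{theo:primitive}
If $(X,L)$ is strongly primitive, then
$$
\sN(U,\sB)\sim\frac{\alpha\beta}{a}\,\tau\bigl(X^\circ(\bA)^\bullet\bigr)\,\sB^a\log(\sB)^{b-1}.
$$
The points of $U(F)$, ordered by height, are equidistributed in $X^\circ(\bA)^\bullet$ with respect to $\tau$. In particular, this
set is the closure of $X^\circ(F)$.
\end{theo}

The remaining step is to pass from vector groups to $N$. For a $T$-equivariant quotient $N'$ of $N$, let $\Gamma$ act on $[N']$, with
$N(\bA)$ acting by left translations and $T(\bQ)$ by conjugation.

\begin{prop}
\label{prop:rigid}
In the setting of Section~\ref{sect:vector}, every family $\nu$ of probability measures on $[N']$ is equal to Haar measure.
\end{prop}

\begin{proof}
We use induction on $\dim N'$. The commutative case is Theorem~\ref{theo:vector}(1). Otherwise choose a central subgroup $Z$ of
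$N'$, contained in the derived group, which is an irreducible representation of $T$. By induction, $\nu_x$ projects to Haar measure
$\mathrm dy$ on $[N'/Z]$. Write $\nu_x=\int\nu_{x,y}\dd y$, where $\nu_{x,y}$ lives on the fibre over $y$, a torsor under $[Z]$.
Suppose that $\nu_{x,y}$ differs from Haar measure on a set of positive measure.

\emph{Step 1.} Every $\Gamma$-invariant measurable function $f$ on $\Omega\times[N'/Z]$ is independent of $y$. Indeed, we may assume
$0\le f\le1$. Then $(1+f(x,y)-\int f(x,\cdot))\,\mathrm dy$ is a family of probability measures, and the induction hypothesis
applies to it.

\emph{Step 2.} For $k\in N'(\bR)$, put $\nu^k_x=(x_\infty kx_\infty^{-1})\nu_x$. This is again a family. Let $\theta^k_x$ be the law
of $z-z'\in[Z]$, where $y$ is uniform and $z,z'$ are drawn independently from $\nu^k_{x,y}$ and $\nu_{x,y}$. Then $\theta^k$ is a
family on $[Z]$ for the homomorphism $c=0$.

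Its Fourier coefficient at $\xi$ is the matrix coefficient, at $x_\infty kx_\infty^{-1}$, of the function
$z'\mapsto\int\psi(\xi(z-z'))\dd\nu_{x,y}(z)$ in $\sL^2([N'])$; here $y$ is the image of $z'$. In particular, it is continuous in
$k$. If $\nu_x$ is not Haar, this coefficient is positive at $k=1$ for some $\xi\ne0$. So $\theta_x^k$ is not Haar for $k$ near $1$.

\emph{Step 3.} We arrange the following on a $\Gamma$-invariant set of $x$ of positive measure. There are a subgroup $\Sigma'$ of
$[Z]$ containing $Z(\bR)$, and characters $e_x$ of $\Sigma'$, such that:
\begin{itemize}
\item each $\nu_{x,y}$ is carried by a single coset of $\Sigma'$;
\item $e_x$ depends equivariantly on $x$ and is nontrivial and continuous on $Z(\bR)$;
\item $\int e_x\dd\theta^1_x\ne0$.
\end{itemize}
If $T$ acts trivially on $Z$, take $\Sigma'=[Z]$ and $e_x=\psi\circ\xi$, with $\xi$ as in Step 2.

Otherwise take $\Sigma'=\Sigma$. By Theorem~\ref{theo:vector}(2), $\theta_x^1(\Sigma)>0$ on a set of positive measure. So the invariant
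set of $(x,y)$ for which $\nu_{x,y}$ charges a coset of $\Sigma$ has positive measure. By Step 1 it has the form
$\Omega_1\times[N'/Z]$. On this set, list the finitely many cosets of largest mass. Draw one point from each, independently, and
replace $\nu_{x,y}$ by the law of their barycenter. This makes sense because $[Z]$ is a $\bQ$-vector space. Outside $\Omega_1$ use
Haar measure.

The new family has the first property on $\Omega_1$. It is not Haar there, since $\Sigma$ is null. Put
$e_x(z)=e(x_\infty^{-1}z_\infty)$ for $z\in\Sigma\subset Z(\bA)$, where $e$ is a nontrivial character of $Z(\bR)$. If $e$ is close
enough to the trivial character, the third property holds on a set of positive measure.

\emph{Step 4.} From now on $k,k',k''$ range over the countable dense subgroup $N'(\bQ)$ of $N'(\bR)$. Consider the condition that
$\nu^k_{x,y}$ and $\nu_{x,y}^{k'}$ are carried by the same coset. By Step 1 it does not depend on $y$. Translating by
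$x_\infty k''x_\infty^{-1}$ then shows that it is unchanged under $(k,k')\mapsto(k''k,k''k')$. So the $k$ for which it holds with
$k'=1$ form a subgroup. This subgroup contains all $k$ near $1$: this is clear if $\Sigma'=[Z]$, and otherwise follows from Step 2
and Theorem~\ref{theo:vector}(2). Every element of $N'(\bQ)$ has roots in $N'(\bQ)$ near $1$, so the subgroup is all of $N'(\bQ)$.

Fix a generic $(x,y)$ and a point $z_0$ of the common coset. Put
$$
\phi(k)=\int e_x(z-z_0)\dd\nu^k_{x,y}(z).
$$
The product $\phi(k)\overline{\phi(k')}$ does not involve $z_0$ and is an invariant function of $(x,y)$. As above, it is independent
of $y$ and unchanged under $(k,k')\mapsto(k''k,k''k')$. Also $|\phi(1)|^2=\int e_x\dd\theta_x^1\neq0$. Hence $\phi/\phi(1)$ is a
character of $N'(\bQ)$. For $k\in Z(\bQ)\subset Z(\bR)$ its value is $e_x(x_\infty k)$, which is not identically $1$. This is a
contradiction, since $Z(\bQ)$ lies in the commutator subgroup of $N'(\bQ)$.
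\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:primitive}]
The statement is unaffected by removing a subset of codimension two from $X^\circ$, so we may assume that $\bar D$ has strict normal
crossings. By Proposition~\ref{prop:upper}, the $\sigma_\sB$ are locally bounded on $X^\circ(\bA)\times\bR$. Let $\sigma$ be a vague
limit along a sequence $\sB\to\infty$. It is $G(F)$-invariant, and $\int_{[N]}n\sigma\dd n=\sigma_\infty$ by
Proposition~\ref{prop:average}. The measure
$$
\int_{[N]}n\sigma\otimes\delta_n\dd n\qquad\text{on }\ (X^\circ(\bA)\times\bR)\times[N]
$$
is invariant under $N(\bA)T(F)$ and projects to $\sigma_\infty$. Its disintegration is an equivariant map from
$X^\circ(\bA)^\bullet\times\bR$ to probability measures on $[N]$. Extend this map by Haar measure to $X^\circ(\bA)\times\bR$.

Restriction of scalars to $\bQ$ preserves the adelic spaces, the action, the heights, the class of $\tau$ and strong primitivity.
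After this restriction, choose a point $o'$ in each of the finitely many $G(\bR)$-orbits in $U(\bR)$. Pull our map back along
$$
\Omega\to X^\circ(\bA)\times\bR,\qquad x\mapsto\bigl(x_\infty o',\,(x_p),\,h+\log\sH_\infty(x_\infty o')\bigr),
$$
which is defined almost everywhere. Proposition~\ref{prop:rigid} shows that the conditional measures are Haar. Thus
$n\sigma=\sigma_\infty$ for almost all $n$. Since $\sigma_\infty$ is $N(\bA)$-invariant, $\sigma=\sigma_\infty$.

Hence $\sigma_\sB\to\sigma_\infty$. The rational points with $\sH_\Delta\le C$ lie in a compact subset of $X^\circ(\bA)$. So
Proposition~\ref{prop:upper} shows that no mass escapes on the set $h\le0$. Integrating over this set, and using
$\int_{-\infty}^0e^{ah}\dd h=1/a$, gives the theorem.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
We may assume that $\bar D$ has strict normal crossings. Take the partition of Proposition~\ref{prop:reduction}. By
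Theorem~\ref{theo:primitive}, the number of points of $\mathcal U_k$ of height at most $\sB$ is asymptotic to
$\mathsf c_k\sB^a\log(\sB)^{b-1}$. Here $\mathsf c_k>0$, because $X_k^\circ(\bA)^\bullet$ is open and nonempty. By
Proposition~\ref{prop:upper}, the series $\mathsf c=\sum_k\mathsf c_k$ converges. Formula \eqref{eqn:BM} now follows from
\eqref{eqn:tail} and Proposition~\ref{prop:reduction}(2).

For $L=-K_X$, Theorem~\ref{theo:primitive} applies to the original $X$, by Example~\ref{exam:anti}. It gives equidistribution and
$\mathsf c=\alpha\beta\,\tau\bigl(\overline{X(F)}\bigr)$, which is Peyre's constant.
\end{proof}

\end{document}
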